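\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\pP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sC}{\mathcal C}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sK}{\mathcal K}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sV}{\mathcal V}
\newcommand{\sY}{\mathcal Y}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tD}{\widetilde D}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\tDe}{\widetilde\Delta}
\newcommand{\ep}{\varepsilon}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
 \newtheorem{add}{Addendum}
 \newtheorem{cor}{Corollary}
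 \newtheorem{lemma}{Lemma}
 \newtheorem*{mlemma}{Main Lemma}
 \newtheorem{prop}{Proposition}
 \newtheorem*{cone}{Cone conjecture in dimension $r$}
 \newtheorem{theorem}{Theorem}
\theoremstyle{definition}
 \newtheorem{df}{Definition}
\theoremstyle{remark}
 \newtheorem*{exa}{Example}
 \newtheorem*{que}{Question}
 \newtheorem*{cau}{Caution}

\newcommand{\step}[1]{\par\medskip\noindent{\sc Step #1:}\ }

\title{TERMINATION WITHOUT ORDERING}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $(X,B)$ be a projective klt pair of any dimension with $K+B$
pseudo-effective. We prove that every sequence of its log flips is
finite if the general fibre of the Iitaka fibration is rationally
connected, or more generally if the MRC quotient of that fibre has
dimension $r\le 2$. For larger $r$ we deduce the same conclusion from
the Morrison--Kawamata cone conjecture for terminal varieties of
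dimension $r$. The method also applies to directed flops and to
Shokurov's $H$-ordered sequences with arbitrary $H$.
\end{abstract}

This note shows that, for a large class of klt pairs of arbitrary
dimension, log flips can be performed in any order.
Shokurov \cite[Theorem~1 and Addendum~1]{Sh09} reached a resulting
model by one specially ordered sequence, assuming the Log Minimal
Model Program (LMMP) in dimension $d-1$ and terminal termination in
dimension $d$. These assumptions have since been removed: every
sequence ordered by an ample divisor terminates \cite{BCHM}
\cite{OA1} \cite[Corollary~1.2]{HH} (see also \cite{HW}).

Much less is known about arbitrary sequences. They terminate for lc
$4$-folds with a $\Q$-boundary \cite{OA3}, hence for effective
$5$-folds by the method of \cite{Bi07}, and for Gorenstein terminal
varieties up to dimension $6$ \cite{Ji}. In all dimensions they
terminate under a bigness assumption \cite{Ha} \cite{HH}; for a klt
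pair it is enough that $-K+s(K+B)$ be big for some real $s$
\cite[Theorem~1.4]{HH}. When $K+B$ is pseudo-effective, this forces
the general fibre of the Iitaka fibration of a minimal model to be of
Fano type. We remove bigness. What remains is a condition on the
non-uniruled part of that fibre, and it is known to hold when this
part has dimension at most $2$.

As in \cite{HQZ} \cite{HLZ}, we bound local volumes along the
sequence. Termination then follows from the argument of \cite{Sh04},
since semicontinuity of minimal log discrepancies (mld's) is now a
theorem \cite{La}. In those papers the volumes are controlled by one
fixed big linear system, which we do not have. Instead we attach to
each model in the sequence its own bounded birational model
(Proposition~\ref{bounded}), and compare the two by differentiating
sections along fibres (Lemma~\ref{division} and Main Lemma).
The towers of Fano fibrations in the first part go back to \cite{DS}
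\cite{Bi24}, and the monotonicity of lc thresholds to \cite{Bi07}.

The base field is $\C$. Varieties, including the base $Z$ of a pair
$(X/Z,B)$, are normal and {\em projective\/}; the only exceptions are
parameter spaces and families over them. Boundaries are real.
A {\em log flip\/} is a diagram $X\to X^\flat\leftarrow X^+/Z$ of
birational contractions, the first nontrivial and the second small,
with $-(K+B)$ and $K_{X^+}+B^+$ ample$/X^\flat$. Thus divisorial
contractions are included.
A {\em valuation\/} is a positive multiple of a divisorial one, and
$a_{X,B}(v)$ is its log discrepancy, extended by homogeneity and by
$0$ on the trivial valuation; $a_X=a_{X,0}$. If $D$ is an
$\R$-Cartier divisor on a birational model of $X$, then $D_X$ is
obtained by pulling $D$ back to a common resolution and pushing it
down to $X$.

For a contraction $Y\to T$, let $r(Y/T)$ be the dimension of the
maximal rationally connected (MRC) quotient of a resolution of its
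general fibre. For a klt pair with $K+B$ pseudo-effective$/Z$, put
$r(X/Z,B)=r(Y/T)$, where $Y\to T$ is the Iitaka fibration, that is,
the contraction of a good minimal model onto the lc model. Such
models exist by (F1) below.

\begin{cone}
Let $F$ be a geometrically irreducible, $\Q$-factorial, terminal
projective variety of dimension $r$ with $K_F\equiv0$, over the
function field of a complex variety. Then there are effective divisors
$D_1,\dots,D_m$ such that every big movable class in $N^1(F)$ is
carried into $\sum\R_{\ge0}D_j$ by a birational automorphism of $F$.
\end{cone}

Here a movable class is a positive combination of classes of linear
systems without fixed components. This is a weak form of the
Morrison--Kawamata conjecture \cite[Conjecture~1.12]{Ka97}. It is
trivial for $r\le1$, and it holds for $r=2$
\cite[Theorem~2.1 and Remark~2.2]{Ka97}.

\begin{theorem}\label{main}
Let $(X/Z,B)$ be a klt pair of any dimension with $K+B$
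pseudo-effective$/Z$, and let $r=r(X/Z,B)$. Suppose that $r\le2$ or,
more generally, that the cone conjecture holds in dimension $r$.
Then every sequence of log flips of $(X/Z,B)$ terminates.
\end{theorem}

So any choice of extremal rays leads to a good log minimal model.
No termination is assumed in any dimension.

Call a sequence of log flips {\em subordinate\/} to an $\R$-Cartier
divisor $G$ if, at each step, the image of $G$ is numerically a
nonnegative multiple of $K+B$ over $X^\flat$. For the contraction of
an extremal ray this says that $G$ is nonpositive on the ray.

\begin{add}\label{second}
Let $(X/Z,B)$ be any klt pair, and let $B'$ be another boundary such
that $(X/Z,B')$ satisfies the assumptions of Theorem~\ref{main}. Then
every sequence of log flips of $(X/Z,B)$ subordinate to $K+B'$
terminates.
\end{add}

\begin{add}\label{index}
If $X$ is $\Q$-factorial and the log flips are extremal, then the
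Cartier indices of all Weil divisors, on all models in all these
sequences, have a common bound.
\end{add}

This falls short of the full termination conjecture. We do not treat
nonklt pairs or nonprojective bases. If $K+B$ is not pseudo-effective,
we need an extra assumption such as that of Addendum~\ref{second} or
Corollary~\ref{fibre}. For $r\ge3$ the theorem is conditional.

\begin{que}
Does the cone conjecture imply termination for all klt pairs?
\end{que}

\begin{cor}\label{rc}
Let $(X,B)$ be a klt pair of dimension $d$ and of numerical log Kodaira
dimension $\nu\ge0$. Every sequence of its log flips terminates in
each of the following cases:
\begin{description}
\item{\rm (1)} the general fibre of the Iitaka fibration is rationally
connected, for instance $X$ is rationally connected and $\nu=0$;
\item{\rm (2)} $\nu=d-3$ and that fibre is uniruled.
\end{description}
\end{cor}

\begin{proof}
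In (1) $r=0$, and in (2) $r\le2$.
\end{proof}

\begin{exa}
Let $S$ be the blowup of the ten nodes of a general rational plane
sextic, and $C\in|-2K_S|$ the transform of the sextic. Then $(S,C/2)$
is klt with $K_S+C/2\equiv0$, and $-K_S$ is not big. The same holds for
$Y=S^m\times\pP^k$, $m\ge1$, with a suitable product boundary $\Delta$.
Take any birational contraction $X\to Y$ and any klt boundary $B$ that
exceeds the crepant pullback of $\Delta$ by an effective exceptional
divisor. Corollary~\ref{rc} applies, although $-K+s(K+B)$ is never big.
\end{exa}

Recall from \cite[Definition~2]{Sh09} that a sequence of log flips is
{\em $H$-ordered\/}, with levels $\lambda_1\ge\lambda_2\ge\dots>0$, if
$K+B+\lambda_iH$ is lc and nef$/Z$ on the $i$-th model and trivial on
the $i$-th contraction. No positivity of $H$ is required.

\begin{cor}\label{ordered}
Let $(X/Z,B)$ and $(X/Z,B+\lambda_1H)$ be klt pairs. An $H$-ordered
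sequence with $\lambda=\lim\lambda_i$ terminates if
$r(X/Z,B+\lambda H)\le2$. Directed flops of a klt minimal model
$(X/Z,B')$ terminate if $r(X/Z,B')\le2$. Under the cone conjecture both
statements hold for all $r$.
\end{cor}

\begin{proof}
The divisor $K+B+\lambda H$ is a limit of the pseudo-effective divisors
$K+B+\lambda_iH$. On the $i$-th contraction it is numerically
$(1-\lambda/\lambda_i)(K+B)$. A directed flop is a log flip of a fixed
klt pair $(X,B'+\ep D)$ which is trivial for $K+B'$. So
Addendum~\ref{second} applies in both cases.
\end{proof}

\begin{cor}\label{fibre}
Let $X\to Z$ be a contraction. Suppose that over a nonempty open subset
of $Z$ there is a klt boundary $B'$ with $K+B'$ relatively numerically
trivial. If $r(X/Z)\le2$, or the cone conjecture holds in dimension
$r(X/Z)$, then log flips$/Z$ terminate for every klt boundary $B$ on
$X$.
\end{cor}

\begin{proof}
On a log resolution take the positive horizontal part of the crepant
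pullback of $B'$. This klt pair has a good minimal model $Y_0\to T/Z$
with $T\to Z$ birational. Every divisor contracted by
$X\dashrightarrow Y_0$ is vertical$/Z$. Make the boundary of $Y_0$
rational, as in the proof of Theorem~\ref{main}. Then
Theorem~\ref{general} below applies, with $G$ the pullback of a
sufficiently large effective ample divisor on $Z$.
\end{proof}

Besides the standard facts of LMMP \cite{BCHM} we use the following
results. The first three rest on recent preprints.
\begin{description}

\item{(F1)} {\em Good models\/} \cite{OA1} \cite{OA2} \cite{LA}.
A klt pair, projective over a quasi-projective base, with $K+B$
relatively pseudo-effective has a good log minimal model. This implies
Geography \cite{Ka11} \cite{SC}. Namely, in a rational polytope of klt
boundaries on a $\Q$-factorial variety, those with $K+B$ relatively
pseudo-effective form a finite union of rational simplices. For each
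simplex, one birational map extracting no divisors gives a weakly lc
model of all its members, with $K+B$ relatively semiample.

\item{(F2)} {\em Semicontinuity\/} \cite{La}.
For a klt pair, $x\mapsto\mld_x(X,B)$ is lower semicontinuous on closed
points. In particular it is at most $\dim X$.

\item{(F3)} {\em Effective adjunction\/} \cite{BFMT}.
Let $h\colon Y\to V$ be a contraction with $-K_Y$ big$/V$. Let
$(Y,\Delta)$ be klt of dimension $\le d$, with $N\Delta$ integral,
$N(K_Y+\Delta)\sim h^*(NL)$ and $NL$ Cartier. Put
$$
a^*(u)=\min\{a_{Y,\Delta}(v)\mid v|_{\C(V)}=u\}.
$$
On a model $V'\to V$ put $B_{V'}=\sum(1-a^*(E))E$ and
$M_{V'}=L_{V'}-K_{V'}-B_{V'}$. There is $c=c(d,N)$ such that, on a
sufficiently high log resolution $V'$, $a^*=a_{V',B_{V'}}$ and
$cM_{V'}$ is a free Cartier divisor.

\item{(F4)} {\em Boundedness\/} \cite[Theorem~1.3]{Bi24}.
Fix $d,R,\ep$. Consider $\ep$-lc pairs $(Y,\Delta)$ of dimension $d$,
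with nonzero multiplicities $\ge\ep$, having a contraction
$h\colon Y\to V$ such that $-K_Y$ is big$/V$,
$K_Y+\Delta\sim_\R h^*L$, and $H-L$ is ample for a very ample $H$ with
$H^{\dim V}\le R$. These pairs are log bounded.

\item{(F5)} {\em Local volume\/} \cite{LX} \cite[Corollary~1.4]{XZ}.
Let $x$ be a closed point of a klt variety $X$ of dimension $d$. If
$a_X(v)^d\vol(v)\ge\delta$ for all valuations centred at $x$, then each
$\Q$-Cartier Weil divisor has index $\le d^d/\delta$ at $x$. Here
$\vol(v)=\lim d!\,t^{-d}\dim\sO_{X,x}/\{g\mid v(g)>t\}$.

\item{(F6)} {\em Discreteness\/} \cite{Na}.
Fix $d$, $I$ and a finite set of multiplicities. The log discrepancies
of prime divisors over $d$-dimensional lc pairs with these
multiplicities, on which $ID$ is Cartier for every Weil divisor $D$,
form a set without accumulation points.
\end{description}
Statement (F3) is the case of \cite[Conjecture~7.13]{PS} with bounded
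fibres, and the uniformity of $c$ follows from b-semiampleness in the
usual way. On the relative anticanonical model the general fibre is a
$1/N$-lc Fano variety, so it is bounded \cite{Bi21}. Hence the generic
fibre, with its boundary, is pulled back from one of finitely many
families with a simultaneous log resolution. The moduli part of each
family is b-semiample \cite{BFMT}. It commutes with this pullback,
being the canonical extension of a Hodge bundle \cite[8.4]{Ko}.

From now on we fix a variety $T$, an effective very ample divisor $H_T$
and a $\Q$-Cartier $\Q$-divisor $L_T$ on it. Both are $0$ if $T$ is a
point. Constants may depend on these data, and every structure map to
$T$ is denoted by $f$. We write $D\approx D'$ if $D-D'$ is numerically
equivalent to the pullback of an $\R$-Cartier divisor on $T$.

\begin{cau}
If the fibres are irregular, $\approx$ is finer than numerical
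equivalence over $T$. We need the finer relation because our log flips
are not defined over $T$.
\end{cau}

\begin{df}
A {\em $T$-pair of index $N$\/} is a klt pair $(Y,\Delta)$ with a
contraction $f\colon Y\to T$ such that $N\Delta$ is integral, $NL_T$ is
Cartier and $N(K_Y+\Delta)\sim f^*(NL_T)$.
\end{df}

The log discrepancies of prime divisors over it lie in
$\frac1N\Z_{>0}$. A crepant birational model$/T$ with effective
boundary is again a $T$-pair of index $N$. An example is a
{\em terminalization\/}: a $\Q$-factorial blowup of exactly the
exceptional divisors with log discrepancy $\le1$.

\begin{df}
Let $P$ be an $\R$-divisor on $Y$, ample$/T$. The couple $(Y,P)$ is
{\em $R$-bounded\/} if there are free Cartier divisors $P_1,\dots,P_k$
on $Y$, $k\le R$, such that:
\begin{description}
\item{\rm (1)} $P\approx\sum p_jP_j$ with all $p_j>0$;
\item{\rm (2)} $H_Y=f^*H_T+\sum P_j$ is very ample and
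$H_Y^{\dim Y}\le R$.
\end{description}
\end{df}

Nothing is required of the ratios of the $p_j$.

\begin{prop}\label{bounded}
Let $(Y_0,\Delta_0)$ be a $T$-pair, and assume the cone conjecture in
dimension $r(Y_0/T)$. There is $R$ such that $(Y,P)$ is $R$-bounded for
every $T$-pair $(Y,\Delta)$ crepant birational$/T$ to $(Y_0,\Delta_0)$
and every $P$ ample$/T$.
\end{prop}

The proof is an induction on dimension, based on two lemmas.

\begin{lemma}[Descent]\label{descent}
For $d,N$ and $\tau<1$ there is $N'$ with the following property. Let
$(Y,\Delta)$ be a $T$-pair of index $N$ and dimension $\le d$, with
uniruled general fibre, and let $P$ be ample$/T$. Then there are a
$T$-pair $(Y',\Delta')$ crepant birational$/T$ to it, a $T$-pair
$(V,\Delta_V)$ of index $N'$, and a contraction $h\colon Y'\to V/T$
such that:
\begin{description}
\item{\rm (1)} $\dim V<\dim Y$, and $-K_{Y'}$ is big$/V$;
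\item{\rm (2)} $\tau a^*\le a_{V,\Delta_V}\le a^*$, with $a^*$ as in
{\rm (F3)};
\item{\rm (3)} on a common resolution $P\approx h^*Q+D$, where $Q$ is
ample$/T$, $D\ge0$, and the image of $D$ on $Y'$ is supported in
$\Delta'$.
\end{description}
\end{lemma}

\begin{proof}
Replace $(Y,\Delta)$ by a terminalization; now $P$ is nef and big$/T$.
The general fibre is terminal and uniruled, so $K_Y$ is not
pseudo-effective$/T$. Let $\lambda>0$ be minimal with $K_Y+\lambda P$
pseudo-effective$/T$. This divisor is not big$/T$. Since $\lambda P$ is
$\R$-linearly equivalent$/T$ to a big klt boundary, \cite{BCHM} gives a
good minimal model $Y'$ and its contraction $h\colon Y'\to V$ onto the
lc model. This proves (1). On a common resolution
$$
K_Y+\lambda P\approx h^*(\lambda Q)+E,
$$
with $Q$ ample$/T$ and $E\ge0$ exceptional$/Y'$. As
$K_Y\approx-\Delta$, we get (3) with $D=(\Delta+E)/\lambda$, where
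$\Delta'$ is the image of $\Delta$.

Apply (F3) to $h$ with $L=f^*L_T$. Take a multiple $N'\ge2$ of $cN$
with $1/N'\le1-\tau$, and a general $M\in|N'M_{V'}|$. Let $\Delta_V$ be
the image of $B_{V'}+M/N'$ on $V$. It is effective because $\Delta'$
is, and $N'(K_V+\Delta_V)\sim f^*(N'L_T)$. Moreover
$a_{V,\Delta_V}(u)=a^*(u)-u(M)/N'$. Finally $u(M)\le a^*(u)$, since
$B_{V'}+M$ has normal crossings and multiplicities $\le1$. This gives
(2) and the klt property.
\end{proof}

\begin{lemma}[Geography in families]\label{family}
For $d,N,R$ there is $R'$ with the following property. Let
$(Y',\Delta')$ be a $T$-pair of index $N$ and dimension $\le d$, and
$\Sigma\supseteq\Supp\Delta'$ a reduced divisor. Assume that $Y'$,
$\Sigma$ and $f^*H_T$ have degree $\le R$ for some very ample divisor.
Let $Y/T$ be birational to $Y'/T$ and let $P$ be ample$/T$ on $Y$.
Suppose that:
\begin{description}
\item{\rm (1)} $a_{Y',\Delta'}(E)\le1$ for every prime divisor $E$ on
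$Y$;
\item{\rm (2)} on a common resolution $P\approx D$, where $D\ge0$ and
the image of $D$ on $Y'$ is supported in $\Sigma$.
\end{description}
Then $(Y,P)$ is $R'$-bounded.
\end{lemma}

\begin{proof}
\step1 {\em A family of resolutions.\/}
The pairs $(Y',\Sigma)$, with their maps to $T$, are bounded. So they
have log resolutions $(\tY,\tS)$ that are fibres of finitely many log
smooth projective families $\sY\to S$ mapping to $T$. Here $\tS$
consists of the transform of $\Sigma$ and the exceptional divisors. We
may assume that $S$ is irreducible and that each stratum has
irreducible fibres. An exceptional divisor over $\tY$ with
$a_{Y',\Delta'}\le1$ is toroidal, and the sum of its weights is at most
$N$. So, after a fixed toroidal blowup of the families, every divisor
with $a_{Y',\Delta'}\le1$ lies on $\tY$. By noetherian induction we may
work with one family and shrink $S$.

\step2 {\em An adjoint divisor.\/}
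Let $\tDe$ be the crepant pullback of $\Delta'$, let $\Gamma$ be its
positive part, and let $\tD=D_{\tY}$. For small $\eta>0$ the boundary
$\Gamma+\eta\tD$ belongs to the cube of divisors supported in $\tS$
with multiplicities in $[0,1-1/(2N)]$. We have
$$
K_{\tY}+\Gamma+\eta\tD\approx(\Gamma-\tDe)+\eta P_{\tY}.
$$
By (1), each prime divisor of $Y$ lies on $\tY$ and is not a component
of $\Gamma-\tDe$. Hence, by the negativity lemma, on a common
resolution
\begin{equation}\label{zar}
K_{\tY}+\Gamma+\eta\tD\approx\eta P+E,\qquad
E\ge0\text{ exceptional}/Y.
\end{equation}
Extend $\tDe,\Gamma,\tD$ to $\sY$ with the same multiplicities. The
divisor $K+\tDe-f^*L_T$ is numerically trivial on one fibre, hence on
all. So $K_\sY+\Gamma+\eta\tD$ is pseudo-effective over $T\times S$.

\step3 {\em Finitely many models.\/}
Apply (F1) to the cube, over $T\times S$, and count the faces among
the simplices. For a simplex with vertices $\Gamma_j$ and model $\sY'$,
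let $\sY'\to\sV$ be the contraction defined by $\sum(K+\Gamma_j)$.
Each $K+\Gamma_j$ descends to a relatively semiample divisor on $\sV$.
Taking multiples and adding multiples of $f^*H_T$, we obtain Cartier
divisors $P_j$ on $\sV$, free$/S$, with $f^*H_T+\sum P_j$ very
ample$/S$. Shrink $S$ so that these finitely many weakly lc models and
contractions restrict to such on every fibre.

The boundary $\Gamma+\eta\tD$ lies in the relative interior of one
simplex. So on the fibre over $s\in S$
$$
K_{\tY}+\Gamma+\eta\tD\approx\sum t_jP_j+E',\qquad t_j>0,\quad
E'\ge0\text{ exceptional}/\sY'_s.
$$
Compare this with (\ref{zar}). The negativity lemma, applied over $Y$
and over $\sY'_s$, gives $E=E'$. Thus $\eta P\approx\sum t_jP_j$. The
contractions of the resolution onto $Y$ and $\sV_s$ contract the same
curves, so $Y\cong\sV_s$. The number of the $P_j$ and the degree of
$f^*H_T+\sum P_j$ take finitely many values.
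\end{proof}

\begin{proof}[Proof of Proposition~\ref{bounded}]
\step1 {\em The non-uniruled quotient.\/}
Apply Lemma~\ref{descent} repeatedly, starting from $Y_0$ and with any
polarizations, until the general fibre over $T$ is not uniruled. It may
be a point. Let $(W,\Delta_W)$ be a terminalization of the last pair,
$N_W$ its index, and $a_W^\circ=a_{W,\Delta_W}$. Varieties of Fano type
are rationally connected \cite{Zh}, so by \cite{GHS} the map
$Y_0\dashrightarrow W$ has rationally connected general fibre. Hence
the generic fibre $F$ of $W/T$ has dimension $r(Y_0/T)$. By
\cite{BDPP}, $K_F$ is pseudo-effective. So $\Delta_W$ is vertical and
$K_F\sim_\Q0$, and the cone conjecture applies to $F$.

Put $\theta_0=N_W/(N_W+1)$. For $\theta>\theta_0$ let $\sC(d,N,\theta)$
be the class of $T$-pairs $(Y,\Delta)$ of dimension $\le d$ and index
$N$, with a dominant map $Y\dashrightarrow W/T$ whose general fibre is
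rationally connected, and with
$$
a_{Y,\Delta}(v)\ge\theta\,a_W^\circ(v|_{\C(W)})\quad\text{for all }v.
$$
By Lemma~\ref{descent}(2), the pairs in the proposition lie in one
class $\sC(d,N,1)$. We prove by induction on $d$ that, for each class,
all the couples $(Y,P)$ are $R$-bounded with one $R$.

\step2 {\em Birational automorphisms of $W$.\/}
We claim that there is a reduced divisor $\Sigma$ on $W$ with the
following property. For any $\R$-divisor $P$ on $W$ that is big and
movable on $F$, there is a birational automorphism $g$ of $W/T$,
isomorphic in codimension $1$, such that $g^*P\approx D_0$ with
$D_0\ge0$ supported in $\Sigma$. (For this passage from the generic
fibre, cf.\ \cite{Ka97} \cite{Li}.)

A birational automorphism of $F$ multiplies a nowhere vanishing
pluricanonical form by a root of unity \cite[Theorem~14.10]{Ue}. So it
preserves $a_W^\circ$. The divisors on $W$ are exactly those with
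$a_W^\circ\le1$, hence it is an isomorphism in codimension $1$ on $W$.
Let $\sN$ be the quotient of $N^1(W)$ by the span of the vertical
divisors. This span has finitely many generators, and every combination
of them becomes effective after adding a multiple of one fixed
pullback from $T$. So it suffices to prove the claim in $\sN$.

Let $\sK$ be the kernel of $\sN\to N^1(F)$. It is a quotient of
$\Pic^0(F)(\C(T))\otimes\R$. The group $A=\Aut^0(F)$ is an abelian
variety of the same dimension as $\Pic^0(F)$
\cite[Theorem~8.3]{Ka85} \cite{Xu}. For a divisor $D$, the map
$\varphi_D(t)=t^*D-D$ is a homomorphism $A\to\Pic^0(F)$, linear in the
numerical class of $D$. If $D$ is a big $\R$-divisor, it is ample on a
general orbit. Then $\varphi_D$ is invertible in
$\Hom(A,\Pic^0(F))\otimes\R$.

The operators $t^*-1$ on $\sN$, for $t\in A(\C(T))$, form an additive
group $\Lambda$, and the product of any two of them is $0$. By the
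above, $\Lambda_\R D=\sK$ if $D$ is big on $F$, where $\Lambda_\R$ is
the real span of $\Lambda$. By the cone conjecture we may assume that
$P\in D+\sK$, where $D$ is a nonnegative combination of the closures of
$D_1,\dots,D_m$. Then $P=(1+\lambda)D$ with $\lambda\in\Lambda_\R$. Fix
a basis of $\Lambda_\R$ inside $\Lambda$. After a translation,
$\lambda$ lies in the parallelepiped spanned by this basis. So $P$ is a
nonnegative combination of the effective divisors $t^*D_j$, where $t$
runs over finitely many translations, one for each vertex. The claim
follows.

\step3 {\em The case $\dim Y=\dim W$.\/}
Here $Y$ is birational to $W$. A prime divisor of $Y$ has
$a_W^\circ\le1/\theta<1+1/N_W$, so it lies on $W$. The divisor $P_W$ is
big and movable on $F$. Composing $W\dashrightarrow Y$ with an
automorphism from Step~2, we may assume $P_W\approx D_0$. On a common
resolution $P_W=P+E$, where $E$ is exceptional$/W$ and hence
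exceptional$/Y$. The divisor $D=D_0-E$ is numerically trivial$/Y$ and
has effective image on $Y$, so it is effective. Now
Lemma~\ref{family} applies with $Y'=W$ and $\Sigma\cup\Supp\Delta_W$.

\step4 {\em Induction.\/}
If $\dim Y>\dim W$, the general fibre of $Y/T$ is uniruled. Fix
$\tau<1$ with $\tau\theta>\theta_0$, and apply Lemma~\ref{descent} to
$(Y,\Delta)$ and $P$. The general fibre of $h$ is rationally connected
and $F$ is not uniruled, so $Y\dashrightarrow W$ factors through $V$.
By (2) of the lemma, $(V,\Delta_V)\in\sC(d-1,N',\tau\theta)$. By
induction $Q\approx\sum q_jQ_j$, where $q_j>0$, the $Q_j$ are free, and
$H_V=f^*H_T+\sum Q_j$ is very ample of bounded degree.

Choose general members of these free systems and put
$$
\Delta^+=\Delta'+\frac12\Bigl(f^*H_T+\sum h^*Q_j\Bigr).
$$
The pair $(Y',\Delta^+)$ is $1/(2N)$-lc, its nonzero multiplicities are
$\ge1/(2N)$, and $K_{Y'}+\Delta^+\sim_\Q h^*(f^*L_T+H_V/2)$. By (F4),
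with $H$ a fixed multiple of $H_V$, it is log bounded. By (3) of the
lemma, $P\approx\sum q_jh^*Q_j+D$. So Lemma~\ref{family} applies with
$\Sigma=\Supp\Delta^+$.
\end{proof}

The next lemma removes the small summands of $\sum p_jP_j$. The cost is
independent of the size of the large ones.

\begin{lemma}[Division]\label{division}
Let $\sY\to S$ be a smooth projective family of $d$-dimensional
varieties. Let $P_j$, $j\in J$, be pullbacks of hyperplanes under
finitely many morphisms from $\sY$ to projective spaces, and let
$I\subseteq J$. There is $C$ such that the following holds on every
fibre $Y$. For each effective $\R$-divisor $D\equiv\sum_{j\in J}p_jP_j$
with $p_j\le1$ for $j\notin I$, and each valuation $v$, there is an
effective divisor $D'\sim\sum_{j\in I}q_jP_j$ such that:
\begin{description}
\item{\rm (1)} $|q_j-p_j|\le C$ for $j\in I$;
\item{\rm (2)} $v(D')\le v(D)+Ca_Y(v)$;
\item{\rm (3)} $u(D')\ge u(D)-Ca_Y(u)$ for every valuation $u$.
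\end{description}
\end{lemma}

\begin{proof}
By noetherian induction we may take $S$ irreducible and shrink it. The
constant $C$ may grow from line to line. Fix $H_0$ very ample$/S$. The
multiplicity of an effective divisor $E$ on $Y$ at a point is at most
its degree, so
\begin{equation}\label{izumi}
u(E)\le(E\cdot H_0^{d-1})\,a_Y(u).
\end{equation}
Thus, for a divisor or a nonzero rational function fixed on $\sY$, the
order along $u$ is at most $Ca_Y(u)$ in absolute value.

\step1 {\em Differential operators.\/}
Let $\varphi\colon\sY\to\sV$ be the contraction$/S$ defined by
$\sum_{j\in I}P_j$, and put
$$
M=K_{\sY/S}+(d+1)H_0+\sum_{j\notin I}P_j.
$$
Let $e_1,\dots,e_b\in\C(\sY)$ be a basis over $\C(\sV)$ of the generic
stalk of $\varphi_*\sO(M)$. The field $\C(\sV)$ is algebraically closed
in $\C(\sY)$. So it is the field of constants for the derivations of
$\C(\sY)$ over $\C(\sV)$. By the Wronskian criterion there are
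differential operators $\Lambda_l$, polynomials in these derivations
with coefficients in $\C(\sY)$, such that
$\Lambda_l(e_m)=\delta_{lm}$. Shrink $S$ so that these data restrict to
each fibre $Y\to V$ and the $e_l$ remain a basis. The restricted
operators are $\C(V)$-linear.

For every rational function $g$ on $Y$ and every $u$,
\begin{equation}\label{diff}
u(\Lambda_lg)\ge u(g)-Ca_Y(u).
\end{equation}
Indeed, let $x_1,\dots,x_d$ be coordinates near the generic point of
the centre of $u$. The form
$\frac{dg}g\wedge dx_2\wedge\dots\wedge dx_d$ has at most a simple pole
along the divisor of $u$. This means that
$u(\partial g/\partial x_1)\ge u(g)-a_Y(u)$, and similarly for the
other coordinates. The poles of our finitely many derivations and
coefficients are controlled by (\ref{izumi}).

\step2 {\em A section of bounded degree on the fibres.\/}
Put $\Theta=\sum_{j\in I}\lceil p_j\rceil P_j$; it is pulled back from
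$V$. The divisor $\Theta+M-K_Y-D-(d+1)H_0$ is nef. So
$\sO_Y(\Theta+M)\otimes\sJ(D)$ is globally generated, where $\sJ$ is
the multiplier ideal \cite[9.4.26]{Laz}. We also have
$$
u(D)-a_Y(u)\le u(\sJ(D))\le u(D).
$$
The first inequality is the definition of $\sJ$. The second follows, as
$m\to\infty$, from the inclusions
$\sO(-\lceil mD\rceil)\subseteq\sJ(mD)\subseteq\sJ(D)^m$
\cite[9.5.20]{Laz}. Hence there is an effective divisor
$D_1=\divi(g)+\Theta+M$ with $v(D_1)\le v(D)$ and
$u(D_1)\ge u(D)-a_Y(u)$ for all $u$.

\step3 {\em One coordinate of the section.\/}
Write $g=\sum g_le_l$ with $g_l=\Lambda_lg\in\C(V)$, and choose $l$
with $v(g_le_l)\le v(g)$. Put $D_2=\divi(g_l)+\Theta$. Then
$$
v(D_2)\le v(D_1)-v(M)-v(e_l)\le v(D)+Ca_Y(v).
$$
Near the centre of any $u$, the divisor $\Theta$ has an equation
$h\in\C(V)$, and $hg_l=\Lambda_l(hg)$. So by (\ref{diff})
$$
u(D_2)=u(hg_l)\ge u(hg)-Ca_Y(u)=u(D_1)-u(M)-Ca_Y(u).
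$$

It remains to remove the poles of $D_2$. The identity
$hg_l=\Lambda_l(hg)$ shows that they lie in a fixed divisor, made of
$\Supp M$ and the poles of the derivations and coefficients. They have
bounded order by the last estimate. They are vertical$/V$, because
$hg_l\in\C(V)$. So there is an effective divisor
$\Theta_0\sim m\sum_{j\in I}P_j$, pulled back from $\sV$ and
independent of $D$ and $v$, such that $D'=D_2+\Theta_0\ge0$. By
(\ref{izumi}), $D'$ satisfies (1--3).
\end{proof}

The following is the argument of \cite{Sh04}, with (F6) in place of the
ascending chain condition (cf.\ \cite{HLZ}).

\begin{prop}\label{mld}
A sequence $X_i\dashrightarrow X_{i+1}$ of small extremal log flips of
$\Q$-factorial klt pairs is finite if the Cartier indices of all Weil
divisors on all $X_i$ are bounded.
\end{prop}

\begin{proof}
Suppose that it is infinite. Let $m_i$ be the least log discrepancy of
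a prime divisor with centre in the $i$-th flipping locus. By (F2) and
(F6) the $m_i$ take finitely many values. After truncation, $m_i\ge m$
for all $i$, with equality infinitely often. Choose $e$ such that, for
infinitely many $i$, the flipping locus contains an $e$-dimensional
subvariety with mld equal to $m$ at its generic point. By (F2),
$$
M_i=\{x\in X_i\mid\mld_x(X_i,B_i)\le m+e\}
$$
is closed. An $e$-dimensional subvariety lies in $M_i$ exactly when the
mld at its generic point is $\le m$, because at its general closed
point the mld is larger by $e$ \cite{Am}. Log discrepancies increase
strictly over the flipping locus. So $M_{i+1}$ meets the flipped locus
in dimension $<e$.

For a complex algebraic set $M$, let $\rho(M)$ be the dimension of the
span of the algebraic $e$-cycles in rational Borel--Moore homology. Let
$U$ be the common open part of $M_i$ and $M_{i+1}$ outside the flipping
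and flipped loci. The localization sequence gives
$\rho(M_{i+1})=\rho(U)\le\rho(M_i)$. The inequality is strict for
infinitely many $i$, since a subvariety of the projective set $M_i$ has
a nonzero class. This is impossible.
\end{proof}

Theorem~\ref{main} is a special case of the following statement, in
which $Y_0$ need not be a minimal model of $X$.

\begin{theorem}\label{general}
Let $(X,B)$ be a klt pair, and $X\dashrightarrow Y_0$ a birational map
to a $T$-pair $(Y_0,\Delta_0)$. Assume the cone conjecture in dimension
$r(Y_0/T)$. Let $G$ be an effective $\R$-Cartier divisor on $X$ whose
support contains $\Supp(f^*H_T)_X$ and all divisors contracted by
$X\dashrightarrow Y_0$. Then every sequence of log flips of $(X,B)$
subordinate to $G$ terminates, and Addendum~\ref{index} holds for these
sequences.
\end{theorem}

\begin{mlemma}
Let $(Y_0,\Delta_0)$ be as in Proposition~\ref{bounded}, and put
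$a_0=a_{Y_0,\Delta_0}$. Let $X'$ be a $\Q$-factorial klt variety
birational to $Y_0$, and let $E_1,\dots,E_s$ be the prime divisors
contracted by $X'\dashrightarrow Y_0$. Suppose that for all valuations
$v$
\begin{equation}\label{hyp}
a_0(v)+\sum_la_0(E_l)\,v(E_l)+v\bigl((f^*H_T)_{X'}\bigr)
\le C_0\,a_{X'}(v).
\end{equation}
Then the Cartier indices of the Weil divisors on $X'$ are bounded in
terms of $(Y_0/T,\Delta_0)$ and $C_0$.
\end{mlemma}

\begin{proof}
After a small blowup we may assume that $Y_0$ is $\Q$-factorial. Let
$d$ be its dimension and $N$ its index. Below, $C$ denotes constants
independent of $X'$ and $v$.

\step1 {\em A linear form.\/}
For an $\R$-Cartier divisor $D$ on any birational model of $X'$ put
$$
\mu_v(D)=v(D_{X'})-v(D).
$$
On a common resolution $D_{X'}-D$ is exceptional$/X'$ and numerically
equivalent to $-D$ over $X'$. By the negativity lemma, $\mu_v$ is
linear in the numerical class of $D$, and nonnegative on nef classes.
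Fix very ample divisors $H_1,\dots,H_b$ spanning $N^1(T)$. Since
$CH_T-H_l$ is nef and $H_T\ge0$, (\ref{hyp}) gives
\begin{equation}\label{base}
\mu_v(f^*H_T)\le Ca_{X'}(v),\qquad \mu_v(f^*H_l)\le Ca_{X'}(v).
\end{equation}

\step2 {\em A bounded model adapted to $X'$.\/}
Let $L$ be an ample divisor on $X'$. The divisor $L_{Y_0}$ is big and
movable, and $K_{Y_0}+\Delta_0\equiv0/T$. By \cite{BCHM} there are a
small modification $Y_0\dashrightarrow Y_1$ and a birational
contraction $Y_1\to Y$, both over $T$, such that $L_{Y_1}$ is the
pullback of a $\Q$-divisor $P$ ample$/T$. With the image $\Delta$ of
$\Delta_0$, the variety $Y$ is a crepant $T$-pair. So
Proposition~\ref{bounded} gives
$$
P\equiv\sum_{j=1}^kp_jP_j+\sum_{l=1}^bt_lf^*H_l,\qquad
p_1\ge\dots\ge p_k>0,\quad t_l\in\R,
$$
with $k$ and $H_Y^d$ bounded. The $H_Y$-degrees of $P_j$ and $f^*H_l$
are bounded. So is the degree of $\Delta\equiv f^*L_T-K_Y$, by
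adjunction to a general curve section. Hence $(Y,\Delta)$ has a log
resolution $\tY$ in one of finitely many families as in
Lemma~\ref{division}, with the $P_j$ and $f^*H_l$ as the given free
divisors. The crepant pullback of $\Delta$ has normal crossings and
multiplicities $\le1-1/N$. Therefore
\begin{equation}\label{comp}
a_{\tY}\le Na_0.
\end{equation}

\step3 {\em The bound $\mu_v(P_j)\le Ca_{X'}(v)$.\/}
Fix $v$. Take a general effective $\Q$-divisor $L'\sim_\Q L$ that
contains neither the centre of $v$, nor any $E_l$, nor the centre of a
divisor contracted by $Y_0\dashrightarrow X'$. Its birational transform
on $Y_1$ is the pullback of an effective divisor $D_*\sim_\Q P$ on $Y$.
Since $Y_1$ and $Y_0$ have the same divisors,
$(D_*)_{X'}=L'+\sum\ord_{E_l}(D_*)E_l$.

We use induction on $j$. Let $D$ be the pullback of $D_*/p_j$ to $\tY$.
As $v(L')=0$,
$$
\mu_v(D)=\sum_l\ord_{E_l}(D)\,v(E_l)-v(D).
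$$
Apply Lemma~\ref{division} to $D$, with $I$ indexing
$P_1,\dots,P_{j-1}$ and all $f^*H_l$. The resulting divisor $D'$ is
effective and $X'$ is $\Q$-factorial, so
$$
\mu_v(D')\ge\sum_l\ord_{E_l}(D')\,v(E_l)-v(D').
$$
Subtract, and use (2--3) of the lemma, (\ref{comp}) and (\ref{hyp}):
$$
\mu_v(D)-\mu_v(D')\le C\sum_la_{\tY}(E_l)\,v(E_l)+Ca_{\tY}(v)
\le Ca_{X'}(v).
$$
On the other hand, by (1) of the lemma and because $\mu_v\ge0$ on nef
classes,
$$
\mu_v(D)-\mu_v(D')\ge
\mu_v(P_j)-C\sum_{i<j}\mu_v(P_i)-C\sum_l\mu_v(f^*H_l).
$$
Induction and (\ref{base}) give the bound for $P_j$. There are
boundedly many steps, so $\mu_v(H_Y)\le Ca_{X'}(v)$.

\step4 {\em Local volume.\/}
For every $M\in|mH_Y|$, (\ref{izumi}) on $\tY$, (\ref{comp}) and
(\ref{hyp}) give
$$
v(M_{X'})=v(M)+m\,\mu_v(H_Y)\le Cm\,a_{X'}(v).
$$
Let $v$ be centred at a closed point $x\in X'$, and let $m$ be such
that $m(H_Y)_{X'}$ is Cartier. A local trivialization at $x$ embeds
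$H^0(Y,mH_Y)$ into
$$
\sO_{X',x}/\{g\mid v(g)>Cm\,a_{X'}(v)\}.
$$
Since $h^0(Y,mH_Y)\ge m^d/d!$, we get
$a_{X'}(v)^d\vol(v)\ge C^{-d}$. The lemma follows from (F5).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
\step1 {\em Reduction to extremal log flips.\/}
Take a $\Q$-factorialization of $X$. For a log flip
$X\to X^\flat\leftarrow X^+$, run LMMP with ample scaling on it over
$X^\flat$. By \cite{BCHM} this ends, after at least one step, with a
$\Q$-factorialization of $X^+$. For some $c\ge0$ the divisor
$G-c(K+B)$ is numerically trivial$/X^\flat$, hence pulled back from
$X^\flat$. So the new steps are subordinate to $G$. Thus we may assume
that all $X_i$ are $\Q$-factorial and all log flips extremal. Then only
finitely many of them are divisorial.

\step2 {\em The inequality {\rm (\ref{hyp})}.\/}
The functions $a_0-a_{X,B}$ and $v\mapsto v(G)$ are the orders of fixed
divisors on a log resolution. Since $(X,B)$ is klt, there is $C$ with
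$a_0(v)+v(G)\le Ca_{X,B}(v)$ for all $v$. Let $G_i$ be the image of $G$
on $X_i$. By the negativity lemma
$$
a_{X,B}\le a_{X_i,B_i}\le a_{X_i},\qquad v(G_i)\le v(G).
$$
A fixed multiple of $G$ dominates $\sum a_0(E)E+(f^*H_T)_X$, where $E$
runs over the divisors contracted by $X\dashrightarrow Y_0$. This
inequality pushes forward to $X_i$, as $X\dashrightarrow X_i$ extracts
no divisors. Hence $X'=X_i$ satisfies (\ref{hyp}), with $C_0$
independent of $i$ and of the sequence. Main Lemma bounds the indices,
and Proposition~\ref{mld} gives termination.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and its addenda]
The theorem is Addendum~\ref{second} with $B'=B$. By (F1), $(X/Z,B')$
has a good log minimal model $Y_0$. Let $f\colon Y_0\to T$ be its
contraction onto the lc model, so that
$K_{Y_0}+B'_0\sim_\R f^*A$, where $B'_0$ is the image of $B'$ and $A$
is ample$/Z$. Written out with finitely many Cartier and principal
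divisors, this relation is a linear system with rational coefficients.
A nearby rational solution gives a klt $\Q$-boundary $\Delta_0$ with
$K_{Y_0}+\Delta_0\sim_\Q f^*L_T$ for some $L_T$. So $(Y_0,\Delta_0)$ is
a $T$-pair, and $r(Y_0/T)=r(X/Z,B')$.

By the definition of a log minimal model,
$$
K+B'\sim_\R(f^*A)_X+E,
$$
where $E\ge0$ contains every divisor contracted by
$X\dashrightarrow Y_0$. After adding a pullback from $Z$, the divisor
$A$ is ample, hence $\R$-linearly equivalent to some $A'\ge\ep H_T$
with $\ep>0$. Then $G=(f^*A')_X+E$ is effective, $\R$-Cartier and
numerically equivalent to $K+B'$ over $Z$. It satisfies the assumptions
of Theorem~\ref{general}, which gives both addenda.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[Am]{Am} F.~Ambro, {\em On minimal log discrepancies},
Math. Res. Lett. 6 (1999), 573--580.

\bibitem[BFMT]{BFMT} B.~Bakker, S.~Filipazzi, M.~Mauri, J.~Tsimerman,
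{\em Baily--Borel compactifications of period images and the
b-semiampleness conjecture of Prokhorov and Shokurov}, preprint, 2025.

\bibitem[Bi07]{Bi07} C.~Birkar, {\em Ascending chain condition for log
canonical thresholds and termination of log flips},
Duke Math. J. 136 (2007).

\bibitem[Bi21]{Bi21} C.~Birkar, {\em Singularities of linear systems
and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem[Bi24]{Bi24} C.~Birkar, {\em Boundedness of Fano type
fibrations}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan,
{\em Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem[BDPP]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun,
T.~Peternell, {\em The pseudo-effective cone of a compact K\"ahler
manifold and varieties of negative Kodaira dimension},
J. Algebraic Geom. 22 (2013).

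\bibitem[DS]{DS} G.~Di Cerbo, R.~Svaldi, {\em Birational boundedness of
low-dimensional elliptic Calabi--Yau varieties with a section},
Compos. Math. 157 (2021).

\bibitem[GHS]{GHS} T.~Graber, J.~Harris, J.~Starr, {\em Families of
rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem[HW]{HW} C.~Hacon, P.~Wang, {\em Termination of the K\"ahler
MMP with scaling}, arXiv:2611.29683.

\bibitem[HLZ]{HLZ} J.~Han, J.~Liu, Z.~Zhuang, {\em Effective
termination of general type MMPs in dimension at most five},
arXiv:2509.01501.

\bibitem[HQZ]{HQZ} J.~Han, L.~Qi, Z.~Zhuang, {\em Boundedness in
general type MMP}, preprint, 2025.

\bibitem[Ha]{Ha} K.~Hashizume, {\em Full termination of MMP for klt
pairs with big boundaries}, arXiv:2609.33679.

\bibitem[HH]{HH} Z.~Hu, Z.~Huang, {\em Termination and finiteness of
log canonical MMPs with an ample divisor in the boundary},
arXiv:2612.37599.

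\bibitem[Ji]{Ji} Y.~Ji, {\em Termination in codimension three for flips
of terminal varieties with difficulty zero}, arXiv:2612.32228.

\bibitem[Ka85]{Ka85} Y.~Kawamata, {\em Minimal models and the Kodaira
dimension of algebraic fiber spaces}, J. Reine Angew. Math. 363 (1985).

\bibitem[Ka97]{Ka97} Y.~Kawamata, {\em On the cone of divisors of
Calabi--Yau fiber spaces}, Internat. J. Math. 8 (1997).

\bibitem[Ka11]{Ka11} Y.~Kawamata, {\em Remarks on the cone of
divisors}, in: Classification of algebraic varieties, EMS, 2011.

\bibitem[Ko]{Ko} J.~Koll\'ar, {\em Kodaira's canonical bundle formula
and adjunction}, in: Flips for 3-folds and 4-folds, Oxford, 2007.

\bibitem[La]{La} A.~Landi, {\em Minimal log discrepancies are lower
semicontinuous and bounded}, arXiv:2611.30971.

\bibitem[Laz]{Laz} R.~Lazarsfeld, {\em Positivity in algebraic geometry
II}, Springer, 2004.

\bibitem[LX]{LX} C.~Li, C.~Xu, {\em Stability of valuations and
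Koll\'ar components}, J. Eur. Math. Soc. 22 (2020).

\bibitem[Li]{Li} Z.~Li, {\em On the relative Morrison--Kawamata cone
conjecture (II)}, preprint, 2023.

\bibitem[LAb]{LA} {\em Log abundance via pluricanonical nonvanishing},
arXiv:2612.25116.

\bibitem[Na]{Na} Y.~Nakamura, {\em On minimal log discrepancies on
varieties with fixed Gorenstein index}, Michigan Math. J. 65 (2016).

\bibitem[OA1]{OA1} OpenAI, {\em Minimal models and Mori fibre spaces
for generalized log canonical $\Q$-pairs}, preprint,
github.com/openai/math, 2026.

\bibitem[OA2]{OA2} OpenAI, {\em Log abundance in characteristic zero},
ibid.

\bibitem[OA3]{OA3} OpenAI, {\em Termination for projective log
canonical fourfolds with rational boundary}, ibid.

\bibitem[PS]{PS} Yu.~Prokhorov, V.V.~Shokurov, {\em Towards the second
main theorem on complements}, J. Algebraic Geom. 18 (2009).

\bibitem[Sh04]{Sh04} V.V.~Shokurov, {\em Letters of a bi-rationalist V.
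Minimal log discrepancies and termination of log flips},
Proc. Steklov Inst. Math. 246 (2004).

\bibitem[Sh09]{Sh09} V.V.~Shokurov, {\em Letters of a bi-rationalist
VII. Ordered termination}, Proc. Steklov Inst. Math. 264 (2009);
preprint, 2006.

\bibitem[SC]{SC} V.V.~Shokurov, S.R.~Choi, {\em Geography of log
models: theory and applications}, Cent. Eur. J. Math. 9 (2011).

\bibitem[Ue]{Ue} K.~Ueno, {\em Classification theory of algebraic
varieties and compact complex spaces}, Lecture Notes in Math. 439,
Springer, 1975.

\bibitem[XZ]{XZ} C.~Xu, Z.~Zhuang, {\em Uniqueness of the minimizer of
the normalized volume function}, Camb. J. Math. 9 (2021).

\bibitem[Xu]{Xu} J.~Xu, {\em Homogeneous fibrations on log Calabi--Yau
varieties}, Manuscripta Math. 162 (2020).

\bibitem[Zh]{Zh} Q.~Zhang, {\em Rational connectedness of log
$\Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006).

\end{thebibliography}

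\end{document}
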